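\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{xmp}[thm]{Example}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}

\title[Lipschitz regularity under the sharp bound on $q/p$]{Lipschitz regularity of weak solutions to non-variational elliptic equations under the sharp bound on $q/p$}
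\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior Lipschitz estimates for the equation $\Div\A(\nabla u)=0$, where the stress field $\A$ is monotone, $p$-elliptic at infinity, and grows at most like $|\xi|^{q-1}$. We assume no potential, no symmetry, no doubling condition, and no upper bound on the derivatives of $\A$. If $p\ge2$ and $n\ge7$, the gradient is estimated in terms of the $W^{1,p}$ norm whenever $q/p<(n-1)/(n-3)$, and this constant is optimal. In every dimension and for every $p>1$, we prove a local sup bound when $1/p-1/q<1/(n-1)$, and we show that bounded solutions are locally Lipschitz when $q/p<1+4(n-2)/(n-1)^2$. The existence of locally Lipschitz solutions to the Dirichlet problem follows.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper deals with the local Lipschitz continuity of weak solutions to equations of the form
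\begin{equation}\label{eq}
\Div\A(\nabla u)=0\quad\text{in}\ \Omega,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $\A\colon\R^n\to\R^n$ is continuous and monotone. The field $\A$ need not be a gradient. Its ellipticity and its growth are governed by two exponents $1<p\le q$, the model assumption being
\begin{equation}\label{model}
\nabla\A(\xi)\lambda\cdot\lambda\gtrsim(1+|\xi|)^{p-2}|\lambda|^2\quad\text{and}\quad|\A(\xi)|\lesssim(1+|\xi|)^{q-1}\quad\text{for all}\ \xi,\lambda\in\R^n.
\end{equation}

For smooth fields with natural growth, that is, when $p=q$ and $|\nabla\A(\xi)|\lesssim(1+|\xi|)^{p-2}$, the boundedness of the gradient is classical \cite{LU,Tol}. The case $p<q$ has been studied systematically since the papers of Marcellini \cite{Mar89,Mar91}; see \cite{MR} for a survey. In \cite{Mar91} it is assumed that $p\ge2$ and that, besides \eqref{model},
\begin{equation}\label{extra}
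|\nabla\A(\xi)|\lesssim(1+|\xi|)^{q-2}\quad\text{and}\quad|\nabla\A(\xi)-\nabla\A(\xi)^{T}|\lesssim(1+|\xi|)^{\frac{p+q}{2}-2}.
\end{equation}
Solutions that belong to $W^{1,q}_\loc$ are then locally Lipschitz if $q/p<n/(n-2)$. In order to construct solutions one needs more, namely a gradient bound in terms of the $W^{1,p}$ norm, and this is proved in \cite{Mar91} for
$$\frac qp<1+\frac2n.$$
In the opposite direction, the examples of \cite{Giaq,Mar91,Hong} show that such a bound fails when $p=2$ and
\begin{equation}\label{counter}
\frac qp>\frac{n-1}{n-3}=1+\frac2{n-3}.
\end{equation}
This leaves the problem of finding the best constant $c_n$ for which $2\le p\le q<c_np$ implies a Lipschitz estimate.

Progress has come mainly from the variational case $\A=\nabla F$, under the first bound in \eqref{extra}. Bella and Sch\"affner \cite{BS20,BS24} proved that local minimizers are locally Lipschitz if $q/p<1+2/(n-1)$, $n\ge3$. For $p\ge2$ they also reached the constant in \eqref{counter}, but only for minimizers that are already in $W^{1,q}_\loc$, and with an estimate in terms of the $W^{1,q}$ norm. The optimality of these conditions is left open in \cite{BS20}. Bounded minimizers are known to be locally Lipschitz if $q<p+2$ \cite{BF,AT}. At the level of $u$ itself the answer is known: Hirsch and Sch\"affner \cite{HS} established local boundedness of minimizers in the optimal range $1/p-1/q\le1/(n-1)$, and \cite{CS} gives an Orlicz version.

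Less is known for equations without a potential. The second condition in \eqref{extra} is dropped in \cite{CMM14,BM}, and dependence on $x$ and $u$ is treated in \cite{CMM24}. To our knowledge, none of the published gradient estimates in terms of the $W^{1,p}$ norm for general equations goes beyond $q/p<1+2/n$. Local boundedness of $W^{1,q}_\loc$ solutions is proved in \cite{CMM23} for $q/p<n/(n-1)$, and Giannone \cite{Gia} extends this to unbalanced Orlicz growth. These two papers allow measurable dependence on $x$, do not need monotonicity, and bound only the size of the stress field. In \cite{Gia}, boundedness is presented as the first step towards gradient regularity.

Here we carry out the step to the gradient for autonomous monotone equations, still bounding only the size of the stress field. We show that, for $p\ge2$ and $n\ge7$, the Lipschitz estimate holds as soon as
$$\frac qp<\frac{n-1}{n-3},$$
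and that neither condition in \eqref{extra} is needed. In view of \eqref{counter}, this determines $c_n$ in these dimensions. The result is a combination of two theorems that hold for all $n\ge2$ and $p>1$. The first gives a sup bound for non-variational equations in the range $1/p-1/q<1/(n-1)$, which is that of \cite{HS} without its endpoint. The second says that bounded solutions are locally Lipschitz under a condition which, for large $p$ and $n$, reads approximately $q/p<1+4/n$. In that regime the admissible gap $q/p-1$ is about twice that of \cite{BS20,BS24}. In dimensions $3\le n\le6$ we obtain explicit bounds, but we do not reach the constant in \eqref{counter}.

\subsection{Organization of the paper}
Section \ref{sec:back} fixes the notation and recalls some elementary facts. The assumptions and the results are stated in Section \ref{sec:main}, together with comments and examples. Section \ref{sec:tech} is devoted to four auxiliary lemmas, and the proofs are given in Section \ref{sec:proof}.

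\section{Background}\label{sec:back}
\subsection{Notation}
We write $\B_r$ for the ball of radius $r$ centered at the origin, $\Q_r=(-r,r)^n$, and $n'=n/(n-1)$. The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $\chi_G$ is the indicator function of a set $G$. For $h\in\R^n$ we set $\Delta_hv(x)=v(x+h)-v(x)$.

\subsection{Monotone fields}
The \emph{monotonicity gap} and the \emph{energy density} of a field $\A$ are
$$\G(\xi,\zeta)=(\A(\xi)-\A(\zeta))\cdot(\xi-\zeta)\quad\text{and}\quad E(\xi)=\G(\xi,0).$$
The field is monotone if $\G\ge0$. Subtracting a constant from $\A$ changes neither $\G$ nor Equation \eqref{eq}. If $\A(0)=0$, then $E(\xi)=\A(\xi)\cdot\xi$ and
\begin{equation}\label{expand}
\G(\xi,\zeta)=E(\xi)+E(\zeta)-\A(\xi)\cdot\zeta-\A(\zeta)\cdot\xi,
\end{equation}
so that a monotone field satisfies
\begin{equation}\label{young}
\A(\xi)\cdot\zeta\le E(\xi)+\A(\zeta)\cdot(\zeta-\xi)\quad\text{for all}\ \xi,\zeta\in\R^n.
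\end{equation}
If $W$ is an antisymmetric matrix, then $\A(\xi)-W\xi$ has the same $\G$ and $E$ as $\A$. It also defines the same equation, because $\Div(W\nabla u)=0$.

\subsection{Iteration lemmas}
The next two statements are Lemmas 6.1 and 7.1 in \cite{Giu}.
\begin{lemma}\label{absorb}
Let $X\colon[r,r']\to[0,\infty)$ be bounded, and let $a\ge0$, $\gamma>0$. If $X(t)\le\frac12X(t')+a(t'-t)^{-\gamma}$ whenever $r\le t<t'\le r'$, then $X(r)\le c(\gamma)a(r'-r)^{-\gamma}$.
\end{lemma}
\begin{lemma}\label{fast}
Let $Z_j\ge0$ satisfy $Z_{j+1}\le ab^jZ_j^{1+\alpha}$, with $a,\alpha>0$ and $b>1$. If $aZ_0^\alpha\le b^{-1/\alpha}$, then $Z_j\to0$.
\end{lemma}

\section{Main result}\label{sec:main}
\subsection{Setting of the problem}
Let $1<p\le q<\infty$ and $L,R\ge1$. We assume that $\A\colon\R^n\to\R^n$ is continuous and that
\begin{align}
\G(\xi,\zeta)&\ge0&&\text{for all}\ \xi,\zeta\in\R^n,\label{A1}\\
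\G(\xi,\zeta)&\ge L^{-1}(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2&&\text{if}\ |\xi|+|\zeta|\ge R,\label{A2}\\
|\A(\xi)|&\le L(1+|\xi|)^{q-1}&&\text{for all}\ \xi\in\R^n.\label{A3}
\end{align}
These conditions follow from \eqref{model}, and they allow any degeneracy for bounded gradients. We call $n,p,q,L,R$ the \emph{data}. The letter $c$ stands for positive constants depending only on the data and on auxiliary exponents. Constants denoted by $C$ may depend on further quantities, which are specified in each case.

If $\A(0)=0$, then \eqref{A2}, and \eqref{young} with $|\zeta|=M$, give
\begin{equation}\label{basic}
|\xi|^p\le c(E(\xi)+1)\quad\text{and}\quad M|\A(\xi)|\le E(\xi)+cM^{q-1}(M+|\xi|)\quad\text{for all}\ \xi\in\R^n,\ M\ge1.
\end{equation}

\subsection{Definition of weak solution}
We use the same notion of solution as \cite{Mar91,CMM23}.
\begin{deff}
A function $u\in W^{1,q}_\loc(\Omega)$ is a weak solution to \eqref{eq} if $\int_\Omega\A(\nabla u)\cdot\nabla\varphi\de x=0$ for every $\varphi\in W^{1,q}(\Omega)$ with compact support in $\Omega$.
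\end{deff}
The $W^{1,q}$ norm will not enter any of our estimates. If $\A=\nabla F$, a \emph{local minimizer} is a function $u\in W^{1,1}_\loc(\Omega)$ such that $F(\nabla u)\in L^1_\loc(\Omega)$ and $\int_{\Omega'}F(\nabla u)\de x\le\int_{\Omega'}F(\nabla u+\nabla\varphi)\de x$ for all open sets $\Omega'\Subset\Omega$ and all $\varphi\in W^{1,1}_0(\Omega')$.

\subsection{Statement of the main result}
In the following statements, $\Omega'\Subset\Omega''\Subset\Omega$ are arbitrary open sets.
\begin{thm}\label{sharp}
Let $\A$ satisfy \eqref{A1}--\eqref{A3}. Assume that $n\ge7$, $p\ge2$, and
\begin{equation}\label{ratio}
\frac qp<\frac{n-1}{n-3}.
\end{equation}
Then every weak solution $u$ to \eqref{eq} is locally Lipschitz continuous, and
\begin{equation}\label{lip}
\|\nabla u\|_{L^\infty(\Omega')}\le C,
\end{equation}
where $C$ depends only on the data, on $\Omega',\Omega''$, and on an upper bound for $\|u\|_{W^{1,p}(\Omega'')}$. The statement is false if $\frac{n-1}{n-3}$ is replaced by any larger number.
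\end{thm}
This is a special case of a result that holds in every dimension. Set $\Gamma(2,p)=\infty$ and, for $n\ge3$,
\begin{equation}\label{Gamma}
\Gamma(n,p)=\inf\bigg\{\frac{\tau\,((n-1)\tau-1)}{(n-2)\tau-p+1}:\ \tau\ge1,\ (n-2)\tau>p-1\bigg\}.
\end{equation}
\begin{thm}\label{general}
Let $n\ge2$, let $\A$ satisfy \eqref{A1}--\eqref{A3}, and let $u$ be a weak solution to \eqref{eq}.

$(i)$ If
\begin{equation}\label{cond0}
\frac1p-\frac1q<\frac1{n-1},
\end{equation}
then $\|u\|_{L^\infty(\Omega')}\le C$, where $C$ depends only on the data, on $\Omega',\Omega''$, and on an upper bound for $\|u\|_{W^{1,p}(\Omega'')}$.

$(ii)$ If $u\in L^\infty(\Omega'')$ and
\begin{equation}\label{cond1}
q-p<\Gamma(n,p),
\end{equation}
then $\|\nabla u\|_{L^\infty(\Omega')}\le C$, where $C$ depends only on the data, on $\Omega',\Omega''$, and on an upper bound for $\|u\|_{L^\infty(\Omega'')}$.
\end{thm}
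\begin{cor}\label{cor}
Let $\A$ satisfy \eqref{A1}--\eqref{A3}, and let \eqref{cond0} and \eqref{cond1} hold. This is the case under the assumptions of Theorem \ref{sharp}.

$(i)$ If $\Omega$ is bounded and $u_0\in W^{1,\frac{p(q-1)}{p-1}}(\Omega)$, then \eqref{eq} has a locally Lipschitz weak solution $u\in u_0+W^{1,p}_0(\Omega)$.

$(ii)$ If $\A=\nabla F$, then every local minimizer is locally Lipschitz.

Condition \eqref{cond0} can be omitted if $u_0$ is bounded, or if the minimizer is locally bounded, respectively.
\end{cor}
\begin{rmk}\label{remark}
$(a)$ For $n\ge3$ one has
\begin{equation}\label{Gammalow}
\Gamma(n,p)\ge\max\Big\{1,\ \frac{4(p-1)}{n-2},\ \frac{4(n-2)p}{(n-1)^2}\Big\}.
\end{equation}
Indeed, the numerator in \eqref{Gamma} is at least $(n-2)\tau^2$. The denominator $d$ satisfies $d\le(n-2)\tau$ and, by the inequality of arithmetic and geometric means, $4(p-1)d\le(n-2)^2\tau^2$ and $4pd\le((n-2)\tau+1)^2\le(n-1)^2\tau^2$.

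$(b)$ If $p\ge2$, $n\ge4$ and \eqref{ratio} holds, then $\frac1p-\frac1q=\frac1p(1-\frac pq)<\frac1{n-1}$. Moreover, $\frac{4(n-2)}{(n-1)^2}\ge\frac2{n-3}$ for $n\ge7$. Hence \eqref{lip} follows from Theorem \ref{general} and \eqref{Gammalow}. The optimality is shown in Example \ref{example}.

$(c)$ In the same way, \eqref{lip} holds for all $p,q$ if $n=2$. For $p\ge2$ and $n=3,4,5,6$, it holds if $q/p$ is smaller than $3$, $2$, $7/4$, $41/25$, respectively. For $p\ge4$ and any $n\ge3$, it holds if $q/p<1+4(n-2)/(n-1)^2$.

$(d)$ The constant in \eqref{ratio} is optimal among those that do not depend on $p\ge2$. We do not claim that \eqref{cond1} is optimal for fixed $p$. For gradient fields satisfying \eqref{extra}, the condition $q<p+2$ of \cite{BF,AT} is weaker than \eqref{cond1} when $p$ is small compared with $n$.

$(e)$ If $\A$ is smooth and $\nabla\A(\xi)\lambda\cdot\lambda>0$ for all $\xi$ and all $\lambda\neq0$, then Lipschitz solutions are smooth, by the theorems of De Giorgi and Schauder.
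\end{rmk}

Let us describe the proof. Write $\sigma=\A(\nabla u)$. The usual argument differentiates the equation and pays for the ellipticity ratio $|\nabla u|^{q-p}$. We work instead with the gap $\G(\nabla u(x),\nabla u(y))$, restricted to the pairs of points at which the slope of $u$ exceeds a large number $M$. The equation bounds the integral of this quantity by the integral of $|\sigma|$ over a small set (Lemma \ref{upper}). In turn, the same quantity controls both the set where $|\nabla u|$ is large and the set where $|\sigma|$ is large (Lemma \ref{lower}). The integrability exponents of $\nabla u$ and of $\sigma$ therefore improve each other, and \eqref{cond1} ensures that the improvement never stops.

The control of $\sigma$ is the main point. It is obtained in a norm adapted to $\A$ and to the level $M$, after subtracting from $\A$ an antisymmetric linear map (Lemma \ref{norm}). A separate difficulty arises in part $(i)$ of Theorem \ref{general}, because \eqref{young} contains a term linear in $\xi$ which is absent from Young's inequality. We cancel it by means of cut-off functions obtained from a fixed point argument (Lemma \ref{cutoff}).

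Several ingredients come from earlier work. The use of Sobolev inequalities on well chosen hypersurfaces, with cut-off functions adapted to the solution, is due to \cite{BS21,BS20,HS}. Looking at pairs of points with large slope is in the spirit of \cite{IL}, and level-dependent geometries are in the spirit of \cite{DiB}. Averages of the monotonicity inequality underlie the representation of monotone operators in \cite{Fit}. The basis in Lemma \ref{norm} is chosen as in Auerbach's lemma, and the level set arguments follow De Giorgi and Stampacchia \cite{Sta}.

\begin{xmp}
Let $\xi''=(\xi_1,\xi_2,0,\dots,0)$ and $J\xi''=(-\xi_2,\xi_1,0,\dots,0)$. The field
$$\A(\xi)=|\xi|^{p-2}\xi+|\xi''|^{q-2}(\xi''+\lambda J\xi'')$$
satisfies \eqref{A1}--\eqref{A3} if $\lambda^2(q-2)^2\le4(q-1)$. If $\lambda\neq0$ and $p<q$, it violates the second condition in \eqref{extra}. One may add to it any continuous monotone field satisfying \eqref{A3}, however irregular.
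\end{xmp}
\begin{xmp}\label{example}
We recall the example of \cite{Giaq,Mar91}, with a small change which ensures \eqref{A2}. Let $n\ge4$, $p=2$ and $q>2\frac{n-1}{n-3}$. Then $a=\frac2{q-2}$ satisfies $2a+2<n-1$. Write $x=(x',x_n)$, let $\Omega=\{|x'|<1,\ 1<x_n<2\}$, and set
$$u(x)=b\,x_n^{1+a}|x'|^{-a},\quad\text{where $b>0$ solves}\quad ab\,(n-3-a)=(a+2)\big(b(1+a)\big)^{q-1}.$$
Since $a(q-1)=a+2$, a computation gives $\Delta_{x'}u+\partial_n\big((\partial_nu)^{q-1}\big)=0$ for $x'\ne0$. Also, $\partial_nu\ge t_0:=b(1+a)$ in $\Omega$. Define
$$F(\xi)=\tfrac12|\xi'|^2+\int_0^{\xi_n}\max\{t_0,|t|\}^{q-2}t\de t.$$
Then $\nabla F$ satisfies \eqref{A1}--\eqref{A3}. Both $|\nabla_{x'}u|^2$ and $|\partial_nu|^q$ are comparable to $|x'|^{-2a-2}\in L^1(\Omega)$. Cutting off near the axis, and using $a<n-3$, we see that $\Div\nabla F(\nabla u)=0$ in the sense of distributions. By mollification, this equation can be tested with any compactly supported $\varphi$ such that $\nabla_{x'}\varphi\in L^2$ and $\partial_n\varphi\in L^q$. By convexity, $u$ is a local minimizer, and it is unbounded along $\{x'=0\}$. The proof of Corollary \ref{cor}$(ii)$ uses the restrictions on $p$ and $q$ only through the estimate \eqref{lip}. Therefore \eqref{lip} is false for these exponents.
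\end{xmp}

\section{Technical lemmas}\label{sec:tech}
Throughout this section, $\A$ satisfies \eqref{A1}--\eqref{A3}. The first lemma will reduce matters to smooth solutions. Put $\mathcal B(\xi)=(1+|\xi|^2)^{\frac{q-2}2}\xi$.
\begin{lemma}\label{regular}
There are smooth fields $\A^\delta$, $0<\delta\le\frac14$, converging to $\A$ locally uniformly as $\delta\to0$, with the following properties. For $0\le\eps\le1$, the field $\A^\delta_\eps=\A^\delta+\eps\mathcal B$ satisfies \eqref{A1}--\eqref{A3} with $cL$ and $2R$ in place of $L$ and $R$. If $\eps>0$, $\Omega$ is bounded and $u_0\in W^{1,q}(\Omega)$, then $\Div\A^\delta_\eps(\nabla v)=0$ has a solution $v\in u_0+W^{1,q}_0(\Omega)$, which is smooth in $\Omega$ and satisfies $\|v\|_{L^\infty}\le\|u_0\|_{L^\infty}$. If $\A=\nabla F$, then $\A^\delta_\eps=\nabla F^\delta_\eps$, where $F^\delta_\eps\ge F$, and $F^\delta_\eps\to F$ locally uniformly as $\delta,\eps\to0$.
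\end{lemma}
\begin{proof}
Let $\phi$ be a smooth, even probability density on pairs $(T,w)\in\R^{n\times n}\times\R^n$, supported where $|T|,|w|\le\delta$. With $\xi^{T,w}=(I+T)\xi+w$, set
$$\A^\delta(\xi)=\iint(I+T)^T\A(\xi^{T,w})\,\phi(T,w)\de T\de w.$$
The gap of $\A^\delta$ at $(\xi,\zeta)$ is the average of $\G(\xi^{T,w},\zeta^{T,w})$. This gives \eqref{A1} and \eqref{A2}, and \eqref{A3} is clear. The mollification in $w$ makes $\A^\delta$ smooth. For $\xi\ne0$, the operators $\partial_{w_i}$ and $|\xi|^{-2}\sum_l\xi_l\partial_{T_{il}}$ act in the same way on functions of $\xi^{T,w}$. Integrating by parts in $T$ when $|\xi|\ge1$, we obtain $|\nabla\A^\delta(\xi)|\le C_\delta(1+|\xi|)^{q-2}$.

Thus, for $\eps>0$, the field $\A^\delta_\eps$ is smooth and non-degenerate, and has natural $q$-growth. Existence follows from the theory of monotone operators, the sup bound from the maximum principle, and interior smoothness from \cite[Chapter 4]{LU} or \cite{Tol} and Schauder theory. If $\A=\nabla F$, we take for $F^\delta_\eps(\xi)$ the average of $F(\xi^{T,w})$ plus $\frac\eps q(1+|\xi|^2)^{q/2}$. Then $F^\delta_\eps\ge F$ by Jensen's inequality.
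\end{proof}
From now on we say that $u$ is a \emph{regular solution} if it is smooth and solves \eqref{eq} in a neighborhood of $\overline{\Q_1}$, for a smooth field $\A$ satisfying \eqref{A1}--\eqref{A3}, $\A(0)=0$, and $\nabla\A(\xi)\lambda\cdot\lambda>0$ for all $\xi$ and all $\lambda\neq0$.

The next lemma constructs the adapted norm. Given a basis $a_1,\dots,a_n$ of $\R^n$, with dual basis $f_1,\dots,f_n$, we consider the mutually dual norms
\begin{equation}\label{norms}
\|\xi\|=\max_i|a_i\cdot\xi|\quad\text{and}\quad\|h\|_*=\sum_i|f_i\cdot h|.
\end{equation}
\begin{lemma}\label{norm}
Assume that $\A(0)=0$. Let $M\ge1$ and $H=2^qLM^q$. Then there are a basis $a_1,\dots,a_n$ and an antisymmetric matrix $W$ such that, for all $\xi,h\in\R^n$ and all $i$,
\begin{gather}
\|\xi\|\le2|\xi|/M,\qquad|h|\le2\|h\|_*/M,\label{N1}\\
a_i\cdot\xi\le1+E(\xi)/H,\label{N2}\\
\|\A(\xi)-W\xi\|_*\le c_1\big(E(\xi)+H+H\|\xi\|\big),\label{N3}
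\end{gather}
where $c_1$ depends only on $n$.
\end{lemma}
\begin{proof}
\emph{Step $1$: the basis.} Let $P$ be the set of all $a\in\R^n$ such that $a\cdot\xi\le1+E(\xi)/H$ for every $\xi$. It is closed, and by \eqref{basic} it contains a neighborhood of the origin. Since $E(\xi)\le H$ for $|\xi|\le M$, we have $|a|\le2/M$ on $P$. Choose $a_1,\dots,a_n\in P$ maximizing $|\det(a_1,\dots,a_n)|$. Then \eqref{N1} and \eqref{N2} hold. By Cramer's rule, $|f_i\cdot a|\le1$ for all $a\in P$, and hence
\begin{equation}\label{polar}
a\cdot\zeta\le1\quad\text{if}\ a\in P\ \text{and}\ \|\zeta\|\le1/n.
\end{equation}

\emph{Step $2$: averaged monotonicity.} Let $\Phi$ be the convex envelope of $E$. We claim that $\Phi(\zeta)\le H$ if $\|\zeta\|\le1/n$. Take $b\in\partial\Phi(\zeta)$ and set $\lambda=b\cdot\zeta-\Phi(\zeta)$. Then $b\cdot\xi\le E(\xi)+\lambda$ for all $\xi$. In particular $\lambda\ge0$, and $b/(H+\lambda)\in P$. By \eqref{polar}, $b\cdot\zeta\le H+\lambda$, which is the claim.

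Consequently, every such $\zeta$ is a convex combination $\sum_k\lambda_k\xi_k$ with $\sum_k\lambda_kE(\xi_k)\le2H$. Fix one, and put $s(\zeta)=\sum_k\lambda_k\A(\xi_k)$. Averaging the inequalities $\G(\xi,\xi_k)\ge0$ and using \eqref{expand}, we get
\begin{equation}\label{av1}
\A(\xi)\cdot\zeta+s(\zeta)\cdot\xi\le E(\xi)+2H\quad\text{for all}\ \xi\in\R^n.
\end{equation}
Averaging once more, in $\xi$, we get
\begin{equation}\label{av2}
s(\zeta')\cdot\zeta+s(\zeta)\cdot\zeta'\le4H\quad\text{if}\ \|\zeta\|,\|\zeta'\|\le1/n.
\end{equation}

\emph{Step $3$: the antisymmetric matrix.} For $\alpha\in\{\pm1\}$, let $s_i^\alpha=\alpha n\,s(\alpha f_i/n)$. By \eqref{av2},
$$\alpha\alpha'\big(s_i^\alpha\cdot f_j+s_j^{\alpha'}\cdot f_i\big)\le4n^2H\quad\text{for}\ \alpha,\alpha'\in\{\pm1\}.$$
For fixed $i,j$, the four left-hand sides add up to zero. Hence each of them has absolute value at most $12n^2H$. Define the antisymmetric matrix $W$ by $Wf_i\cdot f_j=\frac12(s_i^{+1}\cdot f_j-s_j^{+1}\cdot f_i)$. It follows that $|(s_i^\alpha-Wf_i)\cdot f_j|\le18n^2H$, so that $\|s_i^\alpha-Wf_i\|_*\le18n^3H$. Now use \eqref{av1} with $\zeta=\alpha f_i/n$, together with $Wf_i\cdot\xi=-W\xi\cdot f_i$. This gives
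$$\alpha\,(\A(\xi)-W\xi)\cdot f_i\le n(E(\xi)+2H)+18n^3H\|\xi\|$$
for both signs $\alpha$, and \eqref{N3} follows.
\end{proof}
We now construct the cut-off functions. The new feature, compared with \cite{BS21,HS}, is the second inequality in \eqref{C}.
\begin{lemma}\label{cutoff}
Let $\frac12\le t<t'\le1$, $\delta=t'-t$, $I^+=(t,t')$, $I^-=(-t',-t)$, and $G_i^\pm=\{x\in\Q_{t'}:x_i\in I^\pm\}$. Let $m\ge2$, $\Lambda>0$, and let $v\in C^1(\overline{\Q_{t'}})$ be non-negative. Assume that, for every $i$ and each sign,
$$\int_{\Q_{t'}\cap\{x_i=y\}}v\de\mathcal H^{n-1}\le\Lambda$$
for all $y$ in a subset of $I^\pm$ of measure at least $\delta/2$. Then there are $\frac2\delta$-Lipschitz functions $\eta_1,\dots,\eta_n\colon[-t',t']\to[0,1]$, equal to $1$ on $[-t,t]$, monotone on $I^\pm$, and vanishing at $\pm t'$, such that
\begin{equation}\label{C}
\int_{G_i^\pm}\omega_i\pi_i^mv\de x\le2\Lambda\quad\text{and}\quad\bigg|\int_{G_i^\pm}\omega_i\pi_i^m\,\partial_iv\de x\bigg|\le\frac{6m\Lambda}\delta,
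\end{equation}
where $\omega_i=|(\eta_i^m)'(x_i)|$ and $\pi_i=\prod_{j\ne i}\eta_j(x_j)$.
\end{lemma}
\begin{proof}
The $n$-tuples of $\frac2\delta$-Lipschitz functions $[-t',t']\to[0,1]$ form a compact convex set $\mathcal K$ in the uniform topology. Given $(\eta_1,\dots,\eta_n)\in\mathcal K$, define the $C^1$ functions
$$\phi_i(y)=\int_{\Q_{t'}\cap\{x_i=y\}}\pi_i^mv\de\mathcal H^{n-1}.$$
Let $\psi(s)=\min\{1,(2-s)_+\}$ and $c_i^\pm=\big(\int_{I^\pm}\psi(\phi_i/\Lambda)\de y\big)^{-1}$. By assumption, $c_i^\pm\le2/\delta$. Let $\widetilde\eta_i$ be equal to $1$ on $[-t,t]$, with $\widetilde\eta_i'=\mp c_i^\pm\psi(\phi_i/\Lambda)$ on $I^\pm$. Then $\widetilde\eta_i(\pm t')=0$, and $(\eta_i)\mapsto(\widetilde\eta_i)$ maps $\mathcal K$ continuously into itself. By Schauder's theorem it has a fixed point $(\eta_i)$.

For this fixed point, $\phi_i\le2\Lambda$ wherever $\omega_i\ne0$, and $\int_{I^\pm}\omega_i\de y=1$. The first inequality in \eqref{C} follows. With $\Psi(s)=\int_0^s\psi\in[0,\frac32]$, the second integral in \eqref{C} equals
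$$\int_{I^\pm}\omega_i\phi_i'\de y=mc_i^\pm\Lambda\int_{I^\pm}\eta_i^{m-1}\,\frac{\mathrm d}{\mathrm dy}\Psi(\phi_i/\Lambda)\de y.$$
Since $\eta_i^{m-1}$ is monotone between $0$ and $1$, an integration by parts bounds the last integral by $3$ in absolute value.
\end{proof}
Finally, the maximum principle allows one to use Morrey's embedding in dimension $n-1$.
\begin{lemma}\label{holder}
Let $u$ be a regular solution. Let $s>n-1$, $r\ge\frac12$, $\delta>0$ and $r+2\delta<1$. Then
$$\sup_{\B_r}|\Delta_hu|\le C|h|^{1-\frac{n-1}s}\|\nabla u\|_{L^s(\B_{r+2\delta})}\quad\text{for}\ |h|\le\delta,$$
where $C=C(n,s,\delta)$.
\end{lemma}
\begin{proof}
Let $w=\Delta_hu$, $h\ne0$, and $N=\|\nabla u\|_{L^s(\B_{r+2\delta})}$. We have $\|w\|_{L^s(\B_{r+\delta})}\le|h|N$ and $\|\nabla w\|_{L^s(\B_{r+\delta})}\le2N$. Hence there is $\rho\in(r,r+\delta)$ such that $\|w\|_{L^s(\partial\B_\rho)}\le C|h|N$ and $\|\nabla w\|_{L^s(\partial\B_\rho)}\le CN$. Morrey's inequality on the geodesic balls of radius $|h|$ in $\partial\B_\rho$ gives
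$$\sup_{\partial\B_\rho}|w|\le C|h|^{-\frac{n-1}s}\big(\|w\|_{L^s(\partial\B_\rho)}+|h|\,\|\nabla w\|_{L^s(\partial\B_\rho)}\big)\le C|h|^{1-\frac{n-1}s}N.$$
On the other hand, $\Div(a\nabla w)=0$, where $a=\int_0^1\nabla\A(\nabla u+t\nabla w)\de t$ is continuous and positive definite. Therefore $\sup_{\B_\rho}|w|=\sup_{\partial\B_\rho}|w|$.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{sec:proof}
Until Section \ref{sec:conclusion}, $u$ is a regular solution. We write $\sigma=\A(\nabla u)$ and, for brevity, $E=E(\nabla u)=\sigma\cdot\nabla u$.

\subsection{Caccioppoli-type estimates}
\begin{lemma}\label{caccioppoli}
Let $m\ge2$, and let $\bar p\in[p,m]$ satisfy $\frac1{\bar p}\ge\frac1p-\frac1{n-1}$. Let $\frac12\le r<r'\le1$, $k\in\R$ and $U\ge1$ be such that $u\le k+U$ in $\Q_{r'}$, and set $w=(u-k)_+/U$. Then, with $\gamma=q+1+\bar p/p$,
\begin{equation}\label{cacc}
\int_{\Q_r}w^{m-1}E\de x\le\frac c{(r'-r)^\gamma}\Big(U^{q+\frac{2q}{m-1}}\min\big\{1,\|w\|_{W^{1,p}(\Q_{r'})}^{\bar p}\big\}+|\Q_{r'}\cap\{u>k\}|\Big).
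\end{equation}
\end{lemma}
\begin{proof}
We may assume that $w\not\equiv0$ in $\Q_{r'}$. Fix $r\le t<t'\le r'$, let $\delta=t'-t$, and put $X(t)=\int_{\Q_t}w^{m-1}E\de x$. Note that $w^{m+1}\le w^{\bar p}\le1$. By Fubini's theorem, Chebyshev's inequality, and Sobolev's inequality on $(n-1)$-dimensional cubes, $v=w^{m+1}$ satisfies the assumption of Lemma \ref{cutoff} with
$$\Lambda=c\,\delta^{-\bar p/p}\min\big\{1,\|w\|_{W^{1,p}(\Q_{r'})}^{\bar p}\big\}.$$
Let $\eta_i,\omega_i,\pi_i$ be as in that lemma, so that $\omega_i\le2m/\delta$. Testing the equation with $w^m\prod_i\eta_i(x_i)^m$, we obtain
\begin{equation}\label{test}
\frac mUX(t)\le\sum_{i,\pm}\int_{G_i^\pm}\omega_i\pi_i^mw^m\,\sigma\cdot(\pm e_i)\de x.
\end{equation}
Let $T=8nU/\delta$. For $e=\pm e_i$ and $b=\A(Te)$, inequality \eqref{young} gives
$$\sigma\cdot e\le\frac ET+|b|-\frac{b\cdot\nabla u}T,\qquad|b|\le cT^{q-1}.$$
The terms $E/T$ contribute at most $\frac m{2U}X(t')$ to \eqref{test}. Since $w^m\nabla u=\frac U{m+1}\nabla v$ and $U\le T$, the other terms contribute at most
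$$cT^{q-1}\sum_{i,\pm}\bigg(\int_{G_i^\pm}\omega_i\pi_i^mw^m\de x+\sum_{j=1}^n\bigg|\int_{G_i^\pm}\omega_i\pi_i^m\,\partial_jv\de x\bigg|\bigg).$$
For $j=i$ we use the second inequality in \eqref{C}. For $j\ne i$ we integrate by parts in $x_j$, and use that $\omega_i$ does not depend on $x_j$ and that $|\partial_j\pi_i^m|\le\frac{2m}\delta\pi_i^{m-1}$. Thus the expression in parentheses is at most
$$\frac c\delta\bigg(\Lambda+\int_{G_i^\pm}\omega_i\,(\pi_iw)^{m-1}\de x\bigg).$$
For every $\eps\in(0,1]$ we have $(\pi_iw)^{m-1}\le\eps^{-2}\pi_i^mv+\eps^{m-1}\chi_{\{u>k\}}$. Choose $\eps=U^{-q/(m-1)}$ and use the first inequality in \eqref{C}. The outcome is
$$X(t)\le\frac12X(t')+\frac{cU^q}{\delta^{q+1}}\Big(U^{\frac{2q}{m-1}}\Lambda+U^{-q}|\Q_{r'}\cap\{u>k\}|\Big),$$
and Lemma \ref{absorb} gives \eqref{cacc}.
\end{proof}
\begin{prop}\label{bounded}
Assume \eqref{cond0}. If $\|u\|^p_{W^{1,p}(\Q_1)}\le Z$, then $\sup_{\Q_{1/2}}|u|\le C$, where $C$ depends only on the data and on $Z$.
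\end{prop}
\begin{proof}
By \eqref{cond0}, we can choose $\bar p>q$ with $\frac1{\bar p}\ge\frac1p-\frac1{n-1}$, and then $m\ge\max\{2,\bar p\}$ such that
$$\vartheta:=\min\Big\{\bar p-q-\frac{2q}{m-1},\ \frac p{n-1}\Big\}>0.$$
Let $\frac12\le r<r'\le1$ and $U=\sup_{\Q_{r'}}u_+$, and suppose that $U\ge1$. Set
$$k_j=\tfrac U2(1-2^{-j-1}),\qquad r_j=r+2^{-j}(r'-r),\qquad Z_j=\|(u-k_j)_+\|^p_{W^{1,p}(\Q_{r_j})}\le Z,$$
and let $k=\frac12(k_j+k_{j+1})$. The embedding of $W^{1,p}(\Q_{r_j})$ in $L^{pn'}(\Q_{r_j})$ and Chebyshev's inequality yield
$$|\Q_{r_j}\cap\{u>k\}|+\int_{\Q_{r_j}}(u-k_{j+1})_+^p\de x\le c\,2^{jpn'}U^{-\frac p{n-1}}Z_j^{n'}.$$
Apply Lemma \ref{caccioppoli} at the level $k$, with radii $r_{j+1}<r_j$. We have $\|w\|^{\bar p}_{W^{1,p}(\Q_{r_j})}\le U^{-\bar p}Z_j^{\bar p/p}$, and $w\ge2^{-j-4}$ on $\{u>k_{j+1}\}$. Together with the first inequality in \eqref{basic}, this gives
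$$Z_{j+1}\le\frac{c\,b^j}{(r'-r)^\gamma U^\vartheta}\big(Z_j^{\bar p/p}+Z_j^{n'}\big)\le\frac{C\,b^j}{(r'-r)^\gamma U^\vartheta}Z_j^{1+\alpha},$$
where $b>1$ and $\alpha=\min\{\bar p/p,n'\}-1>0$ depend only on the data. By Lemma \ref{fast}, $Z_j\to0$ if $U^\vartheta\ge C(r'-r)^{-\gamma}$, and then $u\le U/2$ in $\Q_r$. In every case, therefore,
$$\sup_{\Q_r}u_+\le\frac12\sup_{\Q_{r'}}u_++C(r'-r)^{-\gamma/\vartheta}.$$
Lemma \ref{absorb} now bounds $\sup_{\Q_{1/2}}u_+$. The same argument applies to $-u$, which solves the equation associated with $-\A(-\xi)$.
\end{proof}

\subsection{Estimates for the monotonicity gap}
Fix the data and a number $S\ge1$. Let $\mathcal S$ be the class of all regular solutions, for all fields with these data, such that $|u|\le S$ in $\Q_1$.
\begin{deff}
An exponent $s>1$ is \emph{admissible for the gradient} if, for every $r<1$, the norms $\|\nabla u\|_{L^s(\B_r)}$ are bounded uniformly over $\mathcal S$. An exponent $\kappa\in(0,1]$ is \emph{admissible for the stress} if, for every $r<1$, there is $C$ such that
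$$\int_G|\sigma|\de x\le C|G|^\kappa\quad\text{for all}\ u\in\mathcal S\ \text{and all measurable}\ G\subset\B_r.$$
\end{deff}
Admissible exponents exist. Indeed, Lemma \ref{caccioppoli} with $\bar p=p$, $m=p+1$, $k=-S-1$ and $U=2S+1$ bounds $\int_{\Q_r}E\de x$ uniformly over $\mathcal S$, for every $r<1$. By \eqref{basic}, $s=p$ is then admissible, and
$$\int_G|\sigma|\de x\le C\big(M^{-1}+M^{q-1}|G|^{1-\frac1p}\big)\quad\text{for all}\ M\ge1.$$
If $|G|\le1$, the choice $M=|G|^{-\kappa}$ with $\kappa=\frac{p-1}{pq}$ bounds the right-hand side by $C|G|^\kappa$. Hence this $\kappa$ is admissible.

Fix $r\in[\frac12,1)$ and let $\delta=(1-r)/4$. For $u\in\mathcal S$, $x\in\B_r$, $e\in\Sph^{n-1}$ and $M\ge1$, define
\begin{equation}\label{D}
D_{M,e}(x)=\int_0^\delta\chi_{\{u(x+te)-u(x)>Mt\}}\;\G\big(\nabla u(x),\nabla u(x+te)\big)\,\frac{\mathrm dt}t.
\end{equation}
\begin{lemma}\label{upper}
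Let $s$ and $\kappa$ be admissible, and set $\beta=\kappa s$ and $\tau=\max\{1,\frac s{n-1}\}$. Then
$$\int_{\B_r}D_{M,e}\de x\le CM^{1-\beta-\tau},$$
where $C$ does not depend on $u\in\mathcal S$, $e$, or $M$.
\end{lemma}
\begin{proof}
Let $0<t<\delta$ and $h=te$. For $N\ge1$ put $G_N=\{x\in\B_{r+\delta}:\Delta_hu(x)>Nt\}$. Since $\|\Delta_hu\|_{L^s(\B_{r+\delta})}\le Ct$, we have $|G_N|\le CN^{-s}$, and so
$$\int_{G_N}|\Delta_h\sigma|\de x\le\int_{G_N}|\sigma|\de x+\int_{G_N+h}|\sigma|\de x\le CN^{-\beta}.$$
Moreover, $|\Delta_hu|\le Ct^{1-1/\tau}$ in $\B_{r+\delta}$. This follows from Lemma \ref{holder} if $\tau>1$, and from $|u|\le S$ if $\tau=1$. Hence $G_N$ is empty unless $t\le CN^{-\tau}$.

Let $\eta$ be a cut-off function between $\B_r$ and $\B_{r+\delta}$. We test $\Div\Delta_h\sigma=0$ with $\eta(\Delta_hu-Mt)_+$, and we write $(\Delta_hu-Mt)_+=t\int_M^\infty\chi_{G_N}\de N$. By \eqref{A1},
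\begin{align*}
\int_{\B_r\cap G_M}\G\big(\nabla u(x),\nabla u(x+h)\big)\de x&\le-\int(\Delta_hu-Mt)_+\,\Delta_h\sigma\cdot\nabla\eta\de x\\
&\le Ct\int_M^\infty N^{-\beta}\chi_{\{t\le CN^{-\tau}\}}\de N.
\end{align*}
Divide by $t$ and integrate over $(0,\delta)$. The right-hand side becomes at most $C\int_M^\infty N^{-\beta-\tau}\de N$, and $\beta+\tau>1$.
\end{proof}
The next lemma is the core of the argument.
\begin{lemma}\label{lower}
Let $u\in\mathcal S$ and $M\ge\max\{R,2S/\delta\}$.

$(i)$ If $x\in\B_r$ and $|\nabla u(x)|\ge3\sqrt n\,M$, then $M^p\le cD_{M,e}(x)$ for some $e\in\{\pm e_1,\dots,\pm e_n\}$.

$(ii)$ There is a probability measure $\mu$ on $\Sph^{n-1}$, depending only on $\A$ and $M$, such that
\begin{equation}\label{key}
E(x)\le c\int_{\Sph^{n-1}}D_{M,e}(x)\de\mu(e)+cM^{q-1}\big(M+|\nabla u(x)|\big)\quad\text{for all}\ x\in\B_r.
\end{equation}
\end{lemma}
\begin{proof}
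$(i)$ Let $\xi_0=\nabla u(x)$, and choose $e$ such that $\xi_0\cdot e\ge|\xi_0|/\sqrt n\ge3M$. The slope $\ell(t)=(u(x+te)-u(x))/t$ satisfies $\ell(0^+)\ge3M$ and $\ell(\delta)\le2S/\delta\le M$. Hence
$$\int_I|\ell'(t)|\de t\ge M,\quad\text{where}\quad I=\{t\in(0,\delta):M<\ell(t)<2M,\ \ell'(t)<0\}.$$
Let $t\in I$ and $\xi=\nabla u(x+te)$. Then $\xi\cdot e=\ell(t)+t\ell'(t)<2M$, so that
$$|\xi_0-\xi|\ge(\xi_0-\xi)\cdot e\ge\max\Big\{M,\ \frac{|\xi_0|}{3\sqrt n},\ t|\ell'(t)|\Big\}.$$
In particular, $|\xi_0|+|\xi|$ is comparable to $|\xi_0-\xi|$. By \eqref{A2}, $c\,\G(\xi_0,\xi)\ge|\xi_0-\xi|^p\ge M^{p-1}t|\ell'(t)|$. Integrating over $I$ with respect to $\mathrm dt/t$ proves $(i)$.

$(ii)$ Let $\eps\in(0,\frac12]$ be a constant depending only on $n$, to be fixed below. Apply Lemma \ref{norm} with $6M/\eps$ in place of $M$. Then $H\le cM^q$, and
\begin{equation}\label{compare}
\|\xi\|\le\frac{\eps|\xi|}{3M},\qquad M|h|\le\frac\eps3\|h\|_*.
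\end{equation}
Set $\widetilde\sigma=\sigma-W\nabla u$. Then $\Div\widetilde\sigma=0$, $\widetilde\sigma\cdot\nabla u=E$, and
\begin{equation}\label{tilde}
\|\widetilde\sigma\|_*\le c_1\big(E+H+H\|\nabla u\|\big).
\end{equation}
Let $K$ be the unit ball of $\|\cdot\|_*$, and define $\mathrm d\mu(e)=(n|K|)^{-1}\|e\|_*^{-n}\de\mathcal H^{n-1}(e)$. By integration in polar coordinates, $\mu$ is a probability measure. Until the end of this proof, $c_n$ denotes constants that depend only on $n$, and not on $\eps$.

If $\|\nabla u(x)\|\le\eps$, then $E(x)\le\eps c_1(E(x)+2H)$ by \eqref{tilde}. For small $\eps$ this gives $E(x)\le H$, and \eqref{key} holds. We may thus assume that $\|\nabla u(x)\|>\eps$.

\emph{Step $1$: a set of points with large slope.} The number
$$\varrho=\max\big\{\|h\|_*:\ |h|\le\delta,\ u(x+h)-u(x)\ge\eps\|h\|_*\big\}$$
is positive, and $\varrho\le2S/\eps$. By \eqref{compare}, the set $2\varrho K$ is contained in $\B_\delta$. For $h\in\B_\delta$ and $k\ge0$, define
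$$g(h)=\max\Big\{\frac{\eps\varrho}2,\ 2\eps\|h\|_*-\frac{3\eps\varrho}2\Big\},\qquad v(h)=u(x+h)-u(x)-g(h),\qquad\U_k=\{v>k\}.$$
Note that $\|\nabla g\|\le2\eps$ a.e. If $\|h\|_*\ge\frac32\varrho$, then $g(h)\ge\eps\|h\|_*$, and hence $v(h)<0$ by the definition of $\varrho$. So $v_+$ has compact support in $\B_\delta$, and $\U_0\subset\frac32\varrho K$. At a point where $\varrho$ is attained we have $g=\eps\varrho/2$. Thus
\begin{equation}\label{height}
\max v\ge\frac{\eps\varrho}2.
\end{equation}
Finally, by \eqref{compare},
\begin{equation}\label{slope}
u(x+h)-u(x)>\frac{\eps\varrho}2\ge\frac\eps3\|h\|_*\ge M|h|\quad\text{for all}\ h\in\U_0.
\end{equation}

\emph{Step $2$: energy estimates on $\U_k$.} In the integrals below, $E$, $\nabla u$ and $\widetilde\sigma$ are evaluated at $x+h$. Since $(v-k)_+$ has compact support,
\begin{equation}\label{zero}
\int_{\U_k}\nabla v\de h=0\quad\text{and}\quad\int_{\U_k}\widetilde\sigma\cdot\nabla v\de h=0.
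\end{equation}
The first identity and \eqref{N2} give $\int_{\U_k}|a_i\cdot\nabla v|\de h=2\int_{\U_k}(a_i\cdot\nabla v)_+\de h\le2\int_{\U_k}(2+E/H)\de h$. Hence
$$\int_{\U_k}\big(\|\nabla u\|+\|\nabla v\|\big)\de h\le c_n\int_{\U_k}\Big(1+\frac EH\Big)\de h.$$
The second identity and \eqref{tilde} then give
$$\int_{\U_k}E\de h=\int_{\U_k}\widetilde\sigma\cdot\nabla g\de h\le c_n\eps\int_{\U_k}(E+H)\de h.$$
For small $\eps$ it follows that $\int_{\U_k}E\de h\le H|\U_k|$. Therefore, for all $k\ge0$,
\begin{equation}\label{means}
\int_{\U_k}\|\nabla v\|\de h\le c_n|\U_k|\quad\text{and}\quad\int_{\U_k}\|\widetilde\sigma\|_*\de h\le c_nH|\U_k|.
\end{equation}

\emph{Step $3$: a lower bound for $|\U_0|$.} Let $V(k)=|\U_k|/|K|$ and $\phi(k)=|K|^{-1}\int(v-k)_+\de h$, so that $\phi'=-V$ a.e. Use the coordinates $h=\sum_iy_ia_i$. In these coordinates $\partial_{y_i}v=a_i\cdot\nabla v$, and $|K|^{-1}\mathrm dh$ is a dimensional multiple of $\mathrm dy$. The Sobolev inequality in $W^{1,1}$, H\"older's inequality and \eqref{means} yield $\phi\le c_nV^{1+1/n}$. Hence $(\phi^{1/(n+1)})'\le-1/c_n$ a.e.\ on $(0,\max v)$, and
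$$\max v\le c_n\phi(0)^{\frac1{n+1}}\le c_nV(0)^{\frac1n}.$$
By \eqref{height},
\begin{equation}\label{density}
(\eps\varrho)^n|K|\le c_n|\U_0|.
\end{equation}

\emph{Step $4$: averaging the gap over $\U_0$.} Put $\G_h=\G(\nabla u(x),\nabla u(x+h))$. Formula \eqref{expand}, for the field $\A(\xi)-W\xi$, and $E\ge0$ give
$$\fint_{\U_0}\G_h\de h\ge E(x)-\widetilde\sigma(x)\cdot\fint_{\U_0}\nabla u\de h-\nabla u(x)\cdot\fint_{\U_0}\widetilde\sigma\de h.$$
By \eqref{zero}, the mean of $\nabla u$ equals that of $\nabla g$, so its norm $\|\cdot\|$ is at most $2\eps$. We use \eqref{tilde} at the point $x$ and the second bound in \eqref{means}. If $4c_1\eps\le1$, we obtain
$$E(x)\le2\fint_{\U_0}\G_h\de h+c_nH\big(1+\|\nabla u(x)\|\big).$$
We now fix $\eps$. By \eqref{compare}, the last term is at most $cM^{q-1}(M+|\nabla u(x)|)$. Finally, \eqref{density}, the inclusion $\U_0\subset\frac32\varrho K$, and \eqref{slope} imply
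$$\fint_{\U_0}\G_h\de h\le\frac c{|K|}\int_{\U_0}\G_h\,\frac{\mathrm dh}{\|h\|_*^n}\le c\int_{\Sph^{n-1}}D_{M,e}(x)\de\mu(e).$$
This proves \eqref{key}.
\end{proof}

\subsection{Improvement of the exponents}
\begin{prop}\label{all}
Assume \eqref{cond1}. Then every $s>1$ is admissible for the gradient.
\end{prop}
\begin{proof}
Let $s$ and $\kappa$ be admissible, and let $\beta$ and $\tau$ be as in Lemma \ref{upper}. All constants below are uniform over $\mathcal S$.

\emph{Step $1$: the gradient.} By Lemma \ref{lower}$(i)$ and Lemma \ref{upper}, for large $M$,
$$\big|\B_r\cap\{|\nabla u|\ge3\sqrt n\,M\}\big|\le CM^{-(\beta+\tau+p-1)}.$$
Hence every exponent in $(1,\beta+\tau+p-1)$ is admissible for the gradient.

\emph{Step $2$: the stress.} Let $\theta\in(0,1)$. Let $G\subset\B_r$ have measure $N^{-s}$, with $N$ so large that $M=N^\theta$ is allowed in Lemma \ref{lower}. By \eqref{basic} and \eqref{key},
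$$|\sigma|\le\frac cM\int_{\Sph^{n-1}}D_{M,e}\de\mu(e)+cM^{q-2}\big(M+|\nabla u|\big)\quad\text{in}\ \B_r.$$
H\"older's inequality gives $\int_G(M+|\nabla u|)\de x\le CN^{1-s}$. Together with Lemma \ref{upper}, this yields
$$\int_G|\sigma|\de x\le C\big(N^{-\theta(\beta+\tau)}+N^{-(s-1-\theta(q-2))}\big).$$
For sets $G$ whose measure is bounded away from zero, the uniform bound on $\|\sigma\|_{L^1(\B_r)}$ suffices. Hence
$$\frac1s\min\big\{s,\ \theta(\beta+\tau),\ s-1-\theta(q-2)\big\}$$
is admissible for the stress, provided that it is positive.

\emph{Step $3$.} Suppose, by contradiction, that the admissible exponents for the gradient are bounded. From now on let $s$ and $\kappa$ denote the suprema of the admissible exponents, and set $\beta=\kappa s>0$ and $\tau=\max\{1,\frac s{n-1}\}$. Passing to the limit in Steps 1 and 2, we get
\begin{gather}
s\ge\beta+\tau+p-1,\label{E1}\\
\beta\ge\min\big\{s,\ \theta(\beta+\tau),\ s-1-\theta(q-2)\big\}\quad\text{for all}\ \theta\in(0,1).\label{E2}
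\end{gather}
Since $s\le(n-1)\tau$, inequality \eqref{E1} gives
\begin{equation}\label{E3}
0<\beta\le(n-2)\tau-p+1.
\end{equation}
This is impossible if $n=2$, so let $n\ge3$. If $\theta>\frac\beta{\beta+\tau}$, the first two entries in \eqref{E2} exceed $\beta$, and therefore the third does not. Letting $\theta\downarrow\frac\beta{\beta+\tau}$ and using \eqref{E1}, we find
$$\frac\beta{\beta+\tau}\,(q-2)\ge s-1-\beta\ge\tau+p-2>0.$$
By \eqref{E3},
$$q-p\ge\tau+\frac{\tau(\tau+p-2)}\beta\ge\tau+\frac{\tau(\tau+p-2)}{(n-2)\tau-p+1}=\frac{\tau\,((n-1)\tau-1)}{(n-2)\tau-p+1}\ge\Gamma(n,p).$$
This contradicts \eqref{cond1}.
\end{proof}
\begin{prop}\label{lipschitz}
Assume \eqref{cond1}. Then $\|\nabla u\|_{L^\infty(\B_{1/2})}\le C$ for all $u\in\mathcal S$, where $C$ depends only on the data and on $S$.
\end{prop}
\begin{proof}
Let $e\in\Sph^{n-1}$, $w=\partial_eu$, $k\ge R$ and $\frac12\le\rho<\rho'\le\frac34$. Put $G_{k,\rho}=\B_\rho\cap\{w>k\}$. Let $\eta$ be a cut-off function between $\B_\rho$ and $\B_{\rho'}$ with $|\nabla\eta|^2+|\nabla^2\eta|\le c(\rho'-\rho)^{-2}$. We test $\Div\partial_e\sigma=0$ with $\eta^2(w-k)_+$. In the term containing $\nabla\eta$, we move the derivative $\partial_e$ away from $\sigma$:
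$$\int_{G_{k,\rho'}}\eta^2\,\nabla\A(\nabla u)\nabla w\cdot\nabla w\de x=\int\sigma\cdot\partial_e\big((w-k)_+\nabla(\eta^2)\big)\de x.$$
On $G_{k,\rho'}$ we have $|\nabla u|\ge R$. There, \eqref{A2} gives $c\,\nabla\A(\nabla u)\nabla w\cdot\nabla w\ge|\nabla u|^{p-2}|\nabla w|^2$, and \eqref{A3} gives $|\sigma|\le c|\nabla u|^{q-1}$. By Young's inequality,
$$\int_{G_{k,\rho'}}\eta^2|\nabla u|^{p-2}|\nabla w|^2\de x\le\frac c{(\rho'-\rho)^2}\int_{G_{k,\rho'}}|\nabla u|^{2q}\de x.$$
Now use the Cauchy--Schwarz inequality, and then H\"older's inequality and Proposition \ref{all} with $s=4nq$:
$$\int\big|\nabla\big(\eta(w-k)_+\big)\big|\de x\le\frac c{\rho'-\rho}\int_{G_{k,\rho'}}|\nabla u|^{2q}\de x\le\frac C{\rho'-\rho}\,|G_{k,\rho'}|^{1-\frac1{2n}}.$$
By Sobolev's inequality, for $l>k$ the left-hand side controls $(l-k)|G_{l,\rho}|^{1-1/n}$. Given $k_*>0$, take $k_j=R+k_*(1-2^{-j})$ and $\rho_j=\frac12+2^{-j-2}$. Then $Z_j=|G_{k_j,\rho_j}|$ satisfies
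$$Z_{j+1}\le\big(C4^j/k_*\big)^{n'}Z_j^{1+\frac1{2(n-1)}}.$$
By Lemma \ref{fast}, $Z_j\to0$ if $k_*$ is large enough, depending only on the data and on $S$. Hence $\partial_eu\le R+k_*$ in $\B_{1/2}$, for every $e$.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}
The rescaling $u(x_0+\rho x)/\rho$ preserves Equation \eqref{eq}. By a covering argument, Propositions \ref{bounded} and \ref{lipschitz} therefore give both parts of Theorem \ref{general} for the solutions in Lemma \ref{regular}, with constants independent of $\eps$ and $\delta$. It remains to pass to the limit. We will use that, by \eqref{A2}, the gap $\G^\delta$ of $\A^\delta$ satisfies
\begin{equation}\label{coercive}
|\xi|^p\le c\big(\G^\delta(\xi,\zeta)+|\zeta|^p+1\big)\quad\text{and}\quad(|\xi-\zeta|-2R)_+^2\le c\,\G^\delta(\xi,\zeta)\,(|\xi|+|\zeta|).
\end{equation}
\begin{proof}[Proof of Theorem \ref{general}]
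Let $u$ be a weak solution. In this proof, all integrals and norms are taken over $\Omega''$. Given $\eps\in(0,1)$, by dominated convergence we can choose $\delta$ such that $\|\A^\delta(\nabla u)-\A(\nabla u)\|_{L^{q/(q-1)}}\le\eps$. Let $v_\eps\in u+W^{1,q}_0(\Omega'')$ be the solution associated with $\A^\delta_\eps$. Testing both equations with $v_\eps-u$ gives
\begin{multline*}
\int\G^\delta(\nabla v_\eps,\nabla u)\de x+\eps\int\big(\mathcal B(\nabla v_\eps)-\mathcal B(\nabla u)\big)\cdot\nabla(v_\eps-u)\de x\\
=\int\big(\A(\nabla u)-\A^\delta_\eps(\nabla u)\big)\cdot\nabla(v_\eps-u)\de x\le C_u\,\eps\,\|\nabla(v_\eps-u)\|_{L^q}.
\end{multline*}
Here $C_u$ may depend on $\|\nabla u\|_{L^q}$, but not on $\eps$. Since $|\xi-\zeta|^q\le c\,(\mathcal B(\xi)-\mathcal B(\zeta))\cdot(\xi-\zeta)+c(1+|\zeta|)^q$, Young's inequality shows that
$$\int\G^\delta(\nabla v_\eps,\nabla u)\de x\le C_u\,\eps.$$
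By \eqref{coercive} and Poincar\'e's inequality, $\limsup_{\eps\to0}\|v_\eps\|_{W^{1,p}}\le C(1+\|u\|_{W^{1,p}})$, with $C$ depending only on the data and on $\Omega''$. Also, $\|v_\eps\|_{L^\infty}\le\|u\|_{L^\infty}$. A subsequence therefore converges weakly in $W^{1,p}(\Omega'')$ to some $v\in u+W^{1,p}_0(\Omega'')$, and $v$ satisfies on $\Omega'$ the bounds claimed for $u$ in $(i)$ and $(ii)$.

By the second inequality in \eqref{coercive} and the Cauchy--Schwarz inequality, $\int(|\nabla v_\eps-\nabla u|-2R)_+\de x\to0$. By weak lower semicontinuity, $|\nabla v-\nabla u|\le2R$ a.e., and hence also $|v-u|\le2R\operatorname{diam}\Omega''$. So the bounds pass from $v$ to $u$.
\end{proof}
Theorem \ref{sharp} now follows from Remark \ref{remark}$(b)$ and Example \ref{example}.
\begin{proof}[Proof of Corollary \ref{cor}]
$(i)$ Let $\A_j=\A^{1/j}_{1/j}$, $j\ge4$, and let $v_j\in u_0+W^{1,q}_0(\Omega)$ be the corresponding solutions. The fields $\A_j(\nabla u_0)$ are bounded in $L^{p/(p-1)}(\Omega)$. Testing with $v_j-u_0$ and using \eqref{coercive}, we see that $(v_j)$ is bounded in $W^{1,p}(\Omega)$. By Theorem \ref{general}, it is bounded in $W^{1,\infty}_\loc(\Omega)$. If $u_0$ is bounded, then so is $(v_j)$, and \eqref{cond0} is not needed.

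Along a subsequence, $v_j\to u\in u_0+W^{1,p}_0(\Omega)$ locally uniformly, while $\nabla v_j$ and $\sigma_j=\A_j(\nabla v_j)$ converge weakly$^*$ in $L^\infty_\loc(\Omega)$ to $\nabla u$ and to some divergence-free field $\sigma$. We conclude by Minty's argument. For $\eta\in C^1_c(\Omega)$,
$$\int\eta\,\sigma_j\cdot\nabla v_j\de x=-\int v_j\,\sigma_j\cdot\nabla\eta\de x\longrightarrow\int\eta\,\sigma\cdot\nabla u\de x.$$
By monotonicity, at a.e.\ point $(\sigma-\A(\zeta))\cdot(\nabla u-\zeta)\ge0$ for all $\zeta\in\R^n$. Since $\A$ is continuous, $\sigma=\A(\nabla u)$.

$(ii)$ By \eqref{A2}, $|\xi|^p\le C(F(\xi)+C)$, so that $u\in W^{1,p}_\loc(\Omega)$. Let $\B\Subset\Omega$ be a ball, and let $u_j$ be mollifications of $u$ converging in $W^{1,p}(\B)$. By Jensen's inequality, $\limsup_j\int_\B F(\nabla u_j)\de x\le\int_\B F(\nabla u)\de x$. Choose $F_j=F^{\delta_j}_{\eps_j}$ such that $\int_\B F_j(\nabla u_j)\de x\le\int_\B F(\nabla u_j)\de x+1/j$. Let $v_j\in u_j+W^{1,q}_0(\B)$ be the solution associated with $\nabla F_j$. It minimizes $\int_\B F_j$ in that class, and $F\le F_j$. Hence
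$$\limsup_j\int_\B F(\nabla v_j)\de x\le\int_\B F(\nabla u)\de x.$$
Thus $(v_j)$ is bounded in $W^{1,p}(\B)$, and also in $L^\infty(\B)$ if $u$ is locally bounded. By Theorem \ref{general}, a subsequence converges weakly to a locally Lipschitz function $v\in u+W^{1,p}_0(\B)$, and $\int_\B F(\nabla v)\de x\le\int_\B F(\nabla u)\de x$.

Comparing $u$ with $(u+v)/2$, we find that $F$ is affine on the segment joining $\nabla u$ and $\nabla v$, a.e.\ in $\B$. Therefore $\G(\nabla u,\nabla v)=0$ a.e., and \eqref{A2} gives $|\nabla u-\nabla v|\le R$ a.e. So $u$ is locally Lipschitz in $\B$.
\end{proof}

\end{document}
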